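\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}{Question}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Tor}{\mathbb{T}}
\newcommand{\Pre}{\mathrm{P}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Est}{\mathrm{Est}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\dec}{\mathrm{dec}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\RNP}{\mathcal{R}_{\mathrm{NP}}}
\newcommand{\RAM}{\mathcal{R}_{\mathrm{AM}}}

\begin{document}
\title[A PCP approach for pressure realization]{A PCP approach for pressure realization\\at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a real number $h$ whose lower bounds of accuracy $1/p$ have certificates that can be checked in time polynomial in $p$, we construct a nearest-neighbor potential on a full shift over some $\Z^d$, with positive rational Boltzmann weights, whose pressure is exactly $h$. Conversely, the lower bounds of every such pressure have Arthur-Merlin certificates. Under the standard hypothesis that derandomizes Arthur-Merlin games, this characterizes the pressures of finite range potentials with rational weights, giving a counterpart at positive temperature of the theorem of Hochman-Meyerovitch (2010). The proof combines self-simulating tilings, probabilistically checkable proofs (PCP), and an exact renormalization whose thermal corrections are computed and cancelled by the tiling itself.
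\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A finite range potential on $\Z^d$ with rational Boltzmann weights is a finite object, and its pressure is a single real number. When $d=1$, this number is the logarithm of an algebraic number. When $d\geq2$, closed formulas are rare, and one asks instead which numbers can occur and how well they can be approximated.

For the entropy of shifts of finite type (SFTs), Hochman and Meyerovitch \cite{HM} answered both questions: the possible values are the nonnegative numbers that are computable from above. Their construction depends on hard constraints. At positive temperature, every constraint is violated with positive density and the pressure is always computable, so the answer has to be different.

The work at positive temperature has concentrated on algorithms. Gamarnik and Katz \cite{GK}, Marcus and Pavlov \cite{MP}, and Brice\~no \cite{B1} expressed the pressure through conditional probabilities. On $\Z^2$, under exponential strong spatial mixing, this yields approximations of accuracy $1/p$ in time polynomial in $p$. Some models with phase transitions were treated in \cite{ABMP}, and Brice\~no \cite{B2} extended the representation to amenable virtually orderable groups. These results show that certain pressures are easy to compute. They leave open what a general pressure looks like.

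In this paper, we address that question. Let $\mathcal{P}$ be the set of pressures of finite range potentials with positive rational weights on full shifts over $\Z^d$, $d\geq1$. Let $\RNP$ be the set of reals whose lower bounds of accuracy $1/p$ can be certified in nondeterministic time polynomial in $p$. Let $\RAM$ be the analogous set for Arthur-Merlin certificates. We prove that
\begin{equation}\label{main}
\RNP\subseteq\mathcal{P}\subseteq\RAM .
\end{equation}
Both inclusions are unconditional. The outer sets coincide under the usual circuit lower bound hypothesis that gives $\mathrm{AM}=\mathrm{NP}$, and then $\mathcal{P}=\RNP$. Thus, under this hypothesis, the only restriction on a pressure is that its lower bounds have short proofs.

The second inclusion is simple. The first presents three difficulties. Firstly, verifying a bound of accuracy $1/p$ may take $p^c$ steps, so in an ordinary tiling it is profitable to corrupt the verification with one defect. We use probabilistically checkable proofs to make cheating cost almost a surface of defects. This is why the dimension depends on $c$. Secondly, thermal fluctuations give each logical state its own free energy, and these volume terms would outweigh any surface cost. We mask the computation so that they cancel. Thirdly, the pressure must equal $h$ exactly. We compute the remaining thermal corrections by a renormalization that is efficient enough for the tiles to carry it out and compensate for the result.

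The paper is organized as follows: In Section \ref{sec2}, we fix definitions and prove the second inclusion. In Section \ref{sec3}, we construct a robust and balanced simulation of one tile set by another. In Section \ref{sec4}, we develop the renormalization and prove the realization theorem (Theorem \ref{realization}). In Section \ref{sec5}, we discuss related work, the sources of our tools, and some consequences.

\section{Preliminaries: potentials, certificates, and polymers}\label{sec2}

\subsection{Potentials and tiles}

Distances in $\Z^d$ and in discrete tori are measured in the $\ell^\infty$ norm. Sites at distance $1$ are {\bf adjacent}, connectedness refers to this adjacency, and $X^r$ is the $r$-neighborhood of a set $X$. We write $[n]=\{0,\dots,n-1\}$.

A {\bf rational potential} is a translation-invariant finite range potential $\Phi$ on a full shift $S^{\Z^d}$, with $S$ finite, such that every weight $\exp[-\Phi(M,x)]$ is a positive rational number. If $Z_n$ is its partition function on $[n]^d$, with free or periodic boundary condition, then its {\bf pressure} satisfies
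\begin{equation}\label{rate}
\Pre(\Phi)=n^{-d}\log Z_n+O(1/n).
\end{equation}

A {\bf tile} is a $2d$-tuple of words, called {\bf colors}, one for each face of the unit cube. A pattern of tiles is {\bf valid} if tiles that share a face have the same color there. Given a finite tile set $\tau$ and rationals $\lambda,\varepsilon>0$, let $\Phi_{\tau,\lambda,\varepsilon}$ be the nearest-neighbor potential on $\tau^{\Z^d}$ that gives weight $\lambda$ to each site and weight $\varepsilon$ to each mismatched face.

\subsection{Certifiable numbers}

Given a real $h$, consider the following promise problem. The input is a positive integer $p$ in unary and an integer $i$. The answer is \emph{yes} if $(i+1)/p\leq h$, and \emph{no} if $i/p>h$.

We write $h\in\RNP$ if this problem is in promise-NP. That is, some polynomial time verifier accepts a {\bf certificate} for every yes-instance, and accepts none for a no-instance. This is essentially Ko's notion of a left NP real number \cite{Ko}. We write $h\in\RAM$ if the problem is in promise-AM, where the verifier may publish random bits before receiving the certificate and may err with probability $1/3$.

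\begin{proposition}\label{converse}
If $\Phi$ is a rational potential, then $\Pre(\Phi)\in\RAM$.
\end{proposition}

\begin{proof}
By Eq. (\ref{rate}), we can take $n=O(p)$ with $n\geq4p$ and error at most $1/(4p)$. Then $\log Z_n\geq n^d(i+3/4)/p$ on yes-instances and $\log Z_n\leq n^d(i+1/4)/p$ on no-instances. These thresholds differ by at least $2$. After clearing denominators, $Z_n$ is the cardinality of a set of strings of polynomial length that is recognizable in polynomial time. The protocol of Goldwasser and Sipser \cite{GS} accepts when such a set has at least $K$ elements and rejects when it has at most $K/2$, which is what we need.
\end{proof}

\subsection{Polymers}

Let $w$ be a complex function on the nonempty connected subsets of a torus. For a set of sites $\Lambda$, let $\Xi(\Lambda)=\sum_{X\subseteq\Lambda}\prod_iw(X_i)$, where the $X_i$ are the components of $X$. We use the following standard form of the cluster expansion.

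\begin{lemma}[\cite{KP}]\label{cluster}
There is a constant $b_d$ such that, if $b\geq b_d$ and $|w(X)|\leq e^{-b|X|}$ for all $X$, then $\Xi(\Lambda)=\exp\sum_{\Gamma\subseteq\Lambda}\phi(\Gamma)$ for all $\Lambda$. The sum is over nonempty connected sets, and
\[
\phi(\Gamma)=\sum_{A\subseteq\Gamma}(-1)^{|\Gamma\setminus A|}\log\Xi(A),\qquad|\phi(\Gamma)|\leq e^{-(b-b_d)|\Gamma|},
\]
where the logarithms are holomorphic in $w$ and vanish at $w=0$.
\end{lemma}

\section{Robust and balanced simulation of tile sets}\label{sec3}

\subsection{Testing polynomials along lines}

We need a weak version of the low degree test of \cite{BFL,BFLS}. We include the short argument.

\begin{lemma}\label{ldt}
Let $q$ be prime, $1\leq\Delta\leq q/(4m)$, and $0\leq\Delta_1,\dots,\Delta_m\leq\Delta$. Given $A:\Fq^m\to\Fq$, let $\eta_i$ be the fraction of lines in direction $i$ on which $A$ is not a polynomial of degree at most $\Delta_i$. Suppose that $\eta:=\sum_i\eta_i\leq2^{-m}/(3\Delta+3)$. Then, outside a fraction $\eta$ of the points, $A$ agrees with a polynomial of degree at most $\Delta_i$ in each $x_i$.
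\end{lemma}

\begin{proof}
The case $m=1$ is trivial. In general, at least half of the slices $x_m=a$ have error sum at most $2\eta$. Apply the inductive hypothesis to $\Delta_m+1$ of them and interpolate in $x_m$. The resulting polynomial equals $A$ on every line in direction $m$ that passes the test and avoids the errors in the chosen slices. So the disagreement set $E$ has density $\mu\leq\eta+2\eta(\Delta+1)\leq1/2$.

On any line that passes the test, $E$ has density $0$ or at least $1-\Delta/q$. The variance of $1_E$ is at most the sum, over the directions, of its mean variance along lines. Therefore $\mu(1-\mu)\leq m\Delta\mu/q+\eta/4$, which gives $\mu\leq\eta$.
\end{proof}

\subsection{The simulation}

Let $\M$ be a deterministic one-tape machine whose input, written on parallel tracks, consists of a word $\omega$ and a tile $c$. If $\M$ accepts, we assume that it has read all of its input and that it outputs an integer $F(c)\geq1$. Let $\tau^+(\omega)$ be the set of tiles accepted with $\omega$.

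Implicit constants may depend on $d$, $t$, and $\M$. A constant is {\bf absolute} if it depends on none of them.

\begin{proposition}\label{sim}
There is an absolute $\alpha>0$ with the following property. Given a large even $d$, $t\in\N$, and $\M$, one can compute integers $\kappa$ and $g$, and define a tile set $\tau(\omega)$ for every large prime $q$ and word $\omega$, such that, with $N=\kappa(q+1)$:
\begin{enumerate}
\item[(S1)] Every color contains $\omega$, and $|\tau(\omega)|\leq N^{2d}$. Membership in $\tau(\omega)$ is decided, effectively in $\M$, in time polynomial in $|\omega|+N$ with an absolute exponent.
\end{enumerate}
If $|\omega|\leq q^{\alpha d}$ and $\M$ halts within $q^{\alpha d}$ steps on all inputs $(\omega,c)$, then also:
\begin{enumerate}
\item[(S2)] A valid pattern on a ball of radius $g$ determines an {\bf origin} in $(\Z/N)^d$, equivariantly under translations, and valid balls with adjacent centers have the same origin. Call a valid pattern on $[N]^d$ with origin $0$ a {\bf macro-tile}. Each macro-tile has a {\bf type} in $\tau^+(\omega)$, exactly $F(c)$ macro-tiles have type $c$, and two macro-tiles match along a face if and only if their types do.
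\item[(S3)] In a valid pattern on the $(t+1)$-neighborhood of a macro-tile, consider the $N^d$ patterns of radius $t+1$ centered in the macro-tile. Up to translation, their multiset depends only on $\omega$, and it can be computed in time $N^{O(1)}$.
\item[(S4)] In an array of arbitrary symbols, call a site {\bf regular} if its ball of radius $g$ is a valid $\tau(\omega)$-pattern with origin $0$. To each cube $Nv+[N]^d$ whose $g$-neighborhood has at most $N^{d-4}$ irregular sites, one can assign a {\bf decoded tile} in $\tau^+(\omega)$, computable from its $2g$-neighborhood in time $\exp(N^d)$. The decoded tiles of two such cubes sharing a face match. A macro-tile with valid surroundings is decoded as its type.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $m=d-2$ and let $\gamma>0$ be a small absolute constant. Put $H=\lfloor q^\gamma\rfloor$, $\nu=2\lfloor\gamma m/2\rfloor$, and $\alpha=\gamma^2/4$. Then $H^{\nu/2}>q^{\alpha d}$.

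\emph{Step 1: algebraic proofs.} For even $n$, a computation with time and space $s^{n/2}$ can be drawn on $[s]^{n/2}\times[s]^{n/2}$ by ordering each factor in boustrophedon fashion. Consecutive points differ by a unit vector. This vector is determined by the \emph{flags} of the point, which say whether each coordinate is first, last, or odd. Hence accepting runs are in bijection with \emph{tableaux} over a fixed alphabet, subject to nearest-neighbor conditions that involve only the flags and the input symbols.

Identify the symbols with elements of $\Fq$, the blank being $0$. For a word $u$, let $\hat u$ be the polynomial in $x_1,\dots,x_\nu$, of degree less than $H$ in each variable, that spells $u$ at the start of the first row of $[H]^\nu$ and vanishes on the rest of $[H]^\nu$. Extend the flags to univariate polynomials of degree less than $H$.

Consider polynomials $C_{\pm1},\dots,C_{\pm d},Y$ with the same degree bounds. The statement that the $C_j$ encode words $c_j$, and that $Y$ is an accepting tableau of $\M$ on $(\omega,c)$, is a conjunction of local conditions. By interpolation, it says that a bounded number of polynomials $\Psi_s$ vanish on $[H]^\nu$. Each $\Psi_s(x)$ is an expression of bounded degree in the flags, in $\hat\omega(x)$, and in the values of the $C_j$ and $Y$ at $x$ and $x+e_i$. Some of these equations force the values to be symbols, and those involving $x+e_i$ are switched off when $x_i$ is last.

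Let $\zeta(z)=\prod_{j\in[H]}(z-j)$. Successive division by the $\zeta(x_i)$ shows that $\Psi_s$ vanishes on $[H]^\nu$ if and only if
\begin{equation}\label{zero}
\Psi_s(x)=\sum_{i\leq\nu}\zeta(x_i)R_{s,i}(x)
\end{equation}
for polynomials $R_{s,i}$ of individual degree $O(H)$; compare \cite{BS}. Call a solution $(C_j,Y,R_{s,i})$ a \emph{proof}. Every proof has $C_j=\hat c_j$ for some $c\in\tau^+(\omega)$. Every such $c$ has a \emph{canonical} proof, the one given by division. We regard the members of a proof as \emph{arrays} on $\Fq^m$, with degree bound $0$ in the last $m-\nu$ variables.

\emph{Step 2: processors.} Place a \emph{processor} at each $x\in[q]^m=\Fq^m$. For each array $A$ and each $i\leq m$, it stores a univariate polynomial $A_{x,i}$ that obeys the degree bound. We impose three rules.
\begin{enumerate}
\item[(a)] The value $A(x):=A_{x,i}(x_i)$ does not depend on $i$, and neighbors in direction $i$ store the same $A_{x,i}$.
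\item[(b)] Eq. (\ref{zero}) holds at $x$, with $A(x+e_i)$ read as $A_{x,i}(x_i+1)$.
\item[(c)] The processors also hold, one symbol each, an accepting tableau on $[q]^m$ of the following nondeterministic machine. Given $\omega$ and $q$, it guesses $c\in\tau^+(\omega)$ and an element of $[F(c)]$, and writes the table of values of the canonical proof of $c$. The $j$th bit of the values at $x'\in\Fq^\nu$ is left in the tape cell $(x',j,0,\dots,0)$. The processor holding that cell in the last row compares the bit with its own data.
\end{enumerate}
The machine in (c) takes time $q^{C\nu}$ with $C$ absolute, so it fits if $\gamma$ is small. The solutions of (a)--(c) are in bijection with the pairs consisting of a tile $c\in\tau^+(\omega)$ and an element of $[F(c)]$.

On its face $\pm i$, the system \emph{displays} the array $C_{\pm i}$. For $i\leq m$, each processor $x$ on that face displays $(C_{\pm i})_{x,i}$. For $i>m$, every processor displays $C_{\pm i}(x)$.

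A processor stores $O(H\log q)$ bits. It also needs $O(\log q)$ bits of advice, such as $x$, the flags, and $\hat\omega(x)$, and these are computable from $(\omega,x)$ within the time allowed in (S1). For small $\gamma$, its checks take fewer than $\sqrt q$ steps.

Replace each processor by a $q\times q$ square in the last two directions. The square contains the tableau of the checks, with the data and advice in its first row. Data are compared with those of neighboring squares cell by cell. The displays in the last two directions are carried to the sides of the square by fixed wires, and all unused cells are blank.

We obtain variables over a fixed alphabet $\Sigma$ at the points of $\{0,\dots,q+1\}^d$. The boundary points carry only the displays, or blanks. For each unit cube $\pi+\{0,1\}^d$, there is a set $W_{\omega,\pi}\subseteq\Sigma^{2^d}$ of allowed patterns. The number of solutions has not changed.

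\emph{Step 3: masking.} Let $Q=|\Sigma|^{2^d}$, and identify $\Sigma$ and $\Sigma^{2^d}$ with subsets of $\Z/Q$. Consider a lattice of \emph{cells}, each with a position $\xi\in(\Z/2Q(q+1))^d$ and a value $u\in(\Z/Q)^2$. Positions increase by $e_i$ in direction $i$. Write
\[
u=(a,a')+\ell(\xi),\qquad\ell(\xi)=(\xi_1+\xi_2,\ \xi_3+\xi_4)\bmod Q.
\]
We require $a$ to be constant on each cube of positions $2Q\pi+[0,2Q)^d$, and $a'$ to be constant on each cube $2Q\pi+[-Q,Q)^d$.

Each aligned cube of side $Q$ lies in one cube of each kind, so it corresponds to a unit cube $\pi$ together with one of its corners. There we want $a$ to belong to $W_{\omega,\pi}$, and $a'$ to be its symbol at that corner. Let $\chi(\xi)=1$ if the pair $-\ell(\xi)$ violates this requirement, and let $\chi'(u)=1$ if $u=0$; otherwise these bits are $0$. We forbid $\chi=\chi'=1$ in every cell. In an aligned cube of side $Q$, exactly $Q^{d-2}$ cells have $u=0$, and in these $(a,a')=-\ell(\xi)$. So this enforces exactly the requirement we want.

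Implement a cell as a network with the following nodes:
\begin{itemize}
\item one node with state $\xi$,
\item one node with state $u$,
\item one node with state $(\chi,\chi')\neq(1,1)$, and
\item for each face $\pm i$, a gate with state $(\xi_i,u)$.
\end{itemize}
Wires carrying $\chi$, $\chi'$, $\xi_i$, or $u$ make these states consistent. Two wires cross each face between cells. One joins the position nodes and carries the position of the upper cell. The other joins the gates and carries the value $u$ of the upper cell, with a component erased if the face separates two cubes of the corresponding kind. The content of every wire is a function of the state at either end.

The distribution of the state of each node over an aligned cube of side $Q$ does not depend on $(a,a')$. For $u$ and $(\xi_i,u)$, this holds because $\xi\mapsto(\xi_i,\ell(\xi))$ is a homomorphism onto $(\Z/Q)^3$. For $(\chi,\chi')$, it holds because the number of ones in each entry is fixed and $(1,1)$ does not occur.

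Draw the network of a cell in a cube of constant side $G$, with the nodes as small cubes and the wires as lattice paths. Since $d\geq3$, for large $G$ this can be done so that everything within distance $t+1$ of any given site of the cell belongs to a single node of that cell or to its wires. A tile of $\tau(\omega)$ records $\omega$, its location modulo $G$, and the content of the node or wire through it. Its colors enforce the evident agreements.

Put $\kappa=2GQ$ and $g=10GQ$. The origin is read from the position node of the cell. Now (S1) and (S2) hold by construction. Each pattern in (S3) is a function of its location modulo $G$ and of the state of one node, so (S3) follows from the distributions just computed.

\emph{Step 4: decoding.} In the situation of (S4), call a processor \emph{good} if all the sites within distance $g$ of the region representing it are regular. Good processors satisfy their checks and agree with their good neighbors, including those across a face of the cube. An irregular site spoils $O(1)$ processors. There are $q^{d-3}$ lines of processors in each direction, so a fraction $O(1/q)$ of them contain a bad processor.

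Read each array at the good processors and set it to $0$ elsewhere. Since $H\leq\sqrt q$, Lemma \ref{ldt} shows that it is $O(1/q)$-close to a polynomial with the right degree bounds, which is unique. On a good line, the stored polynomial either is the restriction of this one or differs from it at half of the points. Hence, at all but a fraction $O(1/q)$ of the points, the processor is good and stores the true restrictions.

Eq. (\ref{zero}) holds at these points and has degree $O(H)$, so it holds identically. The polynomials therefore form a proof of some $c\in\tau^+(\omega)$. This is the decoded tile, and it can be found by exhaustive search. For two cubes that share a face, the two polynomials displayed there agree at most points, so they are equal and the colors match.
\end{proof}

\section{Pressure realization theorem}\label{sec4}

Fix $h\in\RNP$ and a verifier for it. We build a hierarchy of tile sets in which each level simulates the next. There are three steps. First, we rewrite the partition function exactly in terms of the tiles of any given level. Second, we show that the tiles can estimate their own free energy, and so can compare it with a certified lower bound for $h$. Third, we tune the multiplicities $F$ so that this bound is attained.

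\subsection{Scales, labels, and states}

The constants are chosen in the order $d$, $t$, $\M$, $k_0$. The even dimension $d\geq20$ is large in terms of the verifier, $t$ is large in terms of $d$, and the initial level $k_0$ is large in terms of everything else.

For $k\geq k_0$, let $q_k$ be the least prime above $2^{\lceil(11/10)^k\rceil}$. Define
\[
N_k=\kappa(q_k+1),\qquad V_k=\prod_{k_0\leq j<k}N_j^d,\qquad D_k=2^k,\qquad p_k=N_k^{100},
\]
\[
B_{k_0}=N_{k_0}^{3d},\qquad T_k=B_kN_k^{-7},\qquad B_{k+1}=T_kN_k^{d-1},\qquad\Theta=20\cdot3^d.
\]
A tile of level $k$ will occupy $V_k$ sites, a defect of level $k$ will cost $B_k$, and $T_k$ will be the tolerance for the free energy of a tile.

We have $N_{k+1}\leq N_k^{6/5}$ and $\prod_{k_0\leq j<k}N_j\leq N_k^{11}$. It follows that
\begin{equation}\label{scales}
B_k\geq N_k^{3d},\qquad\frac{T_k}{V_k}\geq\frac2{p_k},\qquad\frac{T_{k+1}}{V_{k+1}}\leq N_k^{-8}\frac{T_k}{V_k},\qquad\log N_k=O(D_k^{1/7}).
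\end{equation}
Let $\rho_k$ be the largest value of $V_ki/p_k$ such that $|i|\leq p_k^2$ and $(p_k,i)$ has a certificate. Then
\begin{equation}\label{rho}
hV_k-T_k\leq\rho_k\leq hV_k.
\end{equation}
Choose a rational $\lambda>0$, with $O(\log N_{k_0})$ digits, such that
\begin{equation}\label{lambda}
N_{k_0}^d(h-\log\lambda)-2d\log N_{k_0}\in(2,3).
\end{equation}

The only {\bf label} of level $k_0$ is $\omega_{k_0}=(k_0,\lambda)$. A label $\omega$ of level $k>k_0$ consists of
\begin{itemize}
\item a non-final label of level $k-1$, called its parent,
\item an integer $1\leq F(\omega)\leq N_{k-1}^{3d}$,
\item an integer $|i|\leq p_k^2$ and a certificate for $(p_k,i)$, and
\item a bit declaring whether $\omega$ is {\bf final}.
\end{itemize}
Its {\bf claim} is $r(\omega)=V_ki/p_k$, so $r(\omega)\leq\rho_k$. For non-final $\omega$, let $\tau(\omega)$ be given by Proposition \ref{sim} with $q=q_k$. For final $\omega$, let $\tau(\omega)$ consist of a single tile with all colors equal to $\omega$.

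A {\bf tag} of level $k$ is a pair $(\omega,a)$, where $\omega$ is a label and $a=(o_{k_0},\dots,o_{k-1})$, with $o_j\in[N_j]^d$, is a list of origins. Truncation gives its ancestors $(\omega_j,a_j)$, $j<k$. In Section \ref{secest} we define a rational-valued function $\Est(\omega,a)$. In terms of it, we make the following definitions.
\begin{itemize}
\item A label $\omega$ of level $k>k_0$ is {\bf admissible} if its parent is admissible and the following test is passed. Whenever $\Est(\omega_j,a_j)\geq r(\omega_j)-\Theta T_j$ for all $k_0<j<k$, we require
\begin{equation}\label{adm}
\begin{aligned}
\Est(\omega,a)&\leq r(\omega)+2T_k&&\text{if $\omega$ is not final,}\\
\Est(\omega,a)&<r(\omega)-\Theta T_k&&\text{if $\omega$ is final.}
\end{aligned}
\end{equation}
\item A tag of level $k>k_0$ is {\bf kept} if $\Est(\omega,a)\geq\rho_k-\Theta T_k$, and {\bf discarded} otherwise.
\item A tag is {\bf alive} if its label is admissible and all its ancestors are kept.
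\end{itemize}
The label of level $k_0$ is non-final and admissible, and its tag is kept.

On input $(\omega,c)$, the machine $\M$ accepts if $c\in\tau(\omega')$ for some admissible $\omega'$ with parent $\omega$, and then outputs $F(\omega')$. It rejects as soon as it finds $c$ to be too long. This description refers to the code of $\M$, which is legitimate by the recursion theorem, as in \cite{DRS}. The code does not depend on $k_0$ or $\lambda$, since these are read from $\omega$. The running time is verified in Proposition \ref{estimate}.

Our potential is
\begin{equation}\label{potential}
\Phi=\Phi_{\tau(\omega_{k_0}),\lambda,\varepsilon},\qquad\varepsilon=4^{-3^d(B_{k_0}+D_{k_0})}.
\end{equation}

A {\bf state} of level $k$ is either an alive tag $(\omega,a)$ together with a tile of $\tau(\omega)$, or the error symbol $\bot$. Since $d$ is large in terms of the length of the certificates, there are at most $\exp(N_k^d)$ states. For a configuration $y$ of states on a torus, a site $z$ is a {\bf defect} unless $y$ is a valid pattern with a single tag on $\{z\}^1$. Let $\Def(y)$ be the set of defects.

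An {\bf activity} of level $k$ is a translation-invariant complex function $K(X,y)$, where $X$ is nonempty and connected, that depends on $y$ only through $X^1$. Put
\[
\ord(X,y)=D_k|X|+B_k|X\cap\Def(y)|,\qquad\|K\|=\sup|K(X,y)|e^{\ord(X,y)/2}.
\]
A {\bf field} is a complex function $f$ of the states that depends only on the tag and has $f(\bot)=\rho_k$. It is {\bf controlled} if $\Re f-\rho_k$ is
\begin{itemize}
\item at most $4T_k$ everywhere,
\item at least $-(\Theta+2)T_k$ on kept tags, and
\item at most $-(\Theta-2)T_k$ on discarded tags.
\end{itemize}
Since $r(\omega_j)\leq\rho_j$, every alive tag of level $k>k_0$ satisfies Eq. (\ref{adm}). In particular, alive final tags are discarded.

The {\bf weight} defined by $(f,K)$ is
\begin{equation}\label{weight}
W(y)=\exp\Big(\sum_zf(y_z)\Big)\sum_{X\supseteq\Def(y)}\prod_iK(X_i,y),
\end{equation}
where the $X_i$ are the components of $X$.

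The Boltzmann weight of $\Phi$ has this form. Take $f_{k_0}=\log\lambda$. If $X\subseteq\Def(y)$ and $\bot$ does not occur on $X^1$, let $K_{k_0}(X,y)$ be $\varepsilon$ raised to the number of mismatched faces within $X$. Otherwise let it be $0$. We also set it to $0$ unless every site of $X$ sees such a face in its $1$-neighborhood, a condition that holds for the components of $\Def(y)$. A mismatch is seen by at most $3^d$ sites, so $|K_{k_0}|\leq e^{-\ord}$.

\subsection{Exact renormalization}

Fix a level $k$. We omit the index $k$ and use primes for level $k+1$. Let $\Tor$ be a large torus whose side is divisible by $N$, and let $\Tor'$ be the torus whose side is $N$ times smaller.

\begin{proposition}\label{step}
Suppose that (S2)--(S4) hold for the non-final admissible labels of level $k$. There is a map $\dec$ from configurations of level $k$ on $\Tor$ to configurations of level $k+1$ on $\Tor'$ with the following property. If $f$ is controlled and $\|K\|\leq1$, then
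\[
W'(y'):=\sum_{\dec(y)=y'}W(y)
\]
is the weight defined by a pair $(f',K')$ with $|K'|\leq e^{-\ord'}$. For a tag $(\omega',a')$ with parent $(\omega,a)$,
\begin{equation}\label{field}
f'(\omega',a')=N^df(\omega,a)+c(\omega,a)+\log F(\omega'),
\end{equation}
where $c=O(N^de^{-D/3})$ and $|c|\leq1$. Moreover, $c$ and $K'$ are holomorphic in $(f,K)$.
\end{proposition}

\begin{proof}
\emph{Step 1: extracting short clusters.} In Eq. (\ref{weight}), let $X_*$ be the union of the components of $X$ that contain defects. Sum over the other components using Lemma \ref{cluster}. This gives $\exp\sum_\Gamma\phi(\Gamma,y)$, where $\Gamma$ ranges over the connected sets disjoint from $X_*^1$. The number $\phi(\Gamma,y)$ is defined for every defect-free $\Gamma$, depends only on $y$ on $\Gamma^1$, and has modulus at most $e^{-D|\Gamma|/3}$.

Call $\Gamma$ \emph{short} if $|\Gamma|\leq t$, and \emph{long} otherwise. Define
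\[
U(z,y)=f(y_z)+\sum_{\Gamma\ni z\text{ short, defect-free}}\phi(\Gamma,y)/|\Gamma|.
\]
The sum is $O(e^{-D/3})$, which is less than $N^{-d}$ by Eq. (\ref{scales}). For long $\Gamma$, write $e^\phi=1+(e^\phi-1)$ and expand the product. Let $Y$ be the union of $X_*$ and the long sets selected. Then
\begin{equation}\label{extracted}
W(y)=\exp\Big(\sum_zU(z,y)\Big)\sum_{Y\supseteq\Def(y)}\widetilde K(Y,y).
\end{equation}
Here $X_*$ is recovered from $Y$ as the union of the components that contain defects, and $\widetilde K(Y,y)$ is the product of three factors:
\begin{itemize}
\item the activities of the components of $X_*$,
\item $\exp(-\sum\phi(\Gamma,y))$, over the short defect-free $\Gamma$ that meet $X_*^1$, and
\item the sum of $\prod_\Gamma(e^{\phi(\Gamma,y)}-1)$, over families of long sets with union $Y\setminus X_*$.
\end{itemize}
So $\widetilde K$ is local and multiplicative over distant parts of $Y$. It vanishes unless each component of $Y$ contains a defect or has more than $t$ sites.

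The second factor is $e^{O(|Y|)}$. In the third, take out $e^{-7D|\Gamma|/24}$ from each $e^\phi-1$. What remains sums to at most $\prod_{\Gamma\subseteq Y}(1+2e^{-D|\Gamma|/24})\leq e^{|Y|}$. Thus
\begin{equation}\label{Ktilde}
|\widetilde K(Y,y)|\leq e^{-s/4},\qquad s:=D|Y|+B|Y\cap\Def(y)|.
\end{equation}

By (S3), the sum of $U$ over a macro-tile with tag $(\omega,a)$ and valid surroundings depends only on the tag. Write this sum as $N^df(\omega,a)+c(\omega,a)$, and define $f'$ by Eq. (\ref{field}).

\emph{Step 2: decoding.} For $v\in\Tor'$, call $Nv+[N]^d$ the \emph{block} of $v$. Let $\beta_r(v)$ be the union of the blocks of $\{v\}^r$, and let $n(v)$ be the number of defects in $\beta_3(v)$. Call $v$ \emph{heavy} if $n(v)\geq N^{d-6}$, and \emph{light} otherwise.

A site with no defect within distance $g$ has a tag and an origin, where we take the origin to be $0$ for final tags. Adjacent sites of this kind have the same tag and origin. Join two uniformly random sites of $\beta_2(v)$ by $d$ axis-parallel segments. Each segment lies on a uniformly random line, so the path comes within distance $g$ of a defect with probability $O(n(v)/N^{d-1})$. Hence all but $O(Nn(v))$ sites of $\beta_2(v)$ share one tag and one origin $o_v\in[N]^d$. For light $v$, there are at most $N^{d-4}$ exceptions, and we call this pair the \emph{majority}. Adjacent light sites have the same majority.

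Define $y'=\dec(y)$ as follows. If $v$ is heavy, or if its majority tag is discarded, put $y'_v=\bot$. Otherwise, let $(\omega,a)$ be the majority tag and apply (S4) to the cube
\[
\square_v=Nv+o_v+[N]^d.
\]
This gives a tile of $\tau(\omega')$, for an admissible $\omega'$ with parent $\omega$. Let $y'_v$ be this tile with the tag $(\omega',(a,o_v))$, which is alive. Notice that $y'_v$ depends only on $y$ on $\beta_4(v)$.

By (S4), the configuration $y'$ is \emph{coherent}: adjacent states other than $\bot$ have the same parent tag and the same last origin, and their tiles match if they share a face. In a coherent configuration, every defect is within distance $1$ of a $\bot$, and the cubes $\square_v$ with $y'_v\neq\bot$ are disjoint. Call the sites of $\Tor$ outside these cubes \emph{spare}. Their number is $N^d$ times the number of $\bot$'s, and each lies in a block within distance $1$ of a $\bot$.

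\emph{Step 3: the new activity.} Given a term $(y,Y)$ of Eq. (\ref{extracted}), let the \emph{core} $A\subseteq\Tor'$ consist of the sites where $y'=\bot$ and those whose block meets $Y$. We group the terms according to $A^{10}$, which contains $\Def(y')$.

For coherent $y'$ and given $Y$, the two conditions $\dec(y)=y'$ and $\Def(y)\subseteq Y$ are together equivalent to the following:
\begin{enumerate}
\item[(i)] for $v\notin A^4$, the cube $\square_v$ carries a macro-tile with the type and parent tag prescribed by $y'_v$;
\item[(ii)] $\dec(y)=y'$ on $A^4$, and the defects of $y$ in the blocks of $A^6$ belong to $Y$.
\end{enumerate}
Indeed, (i) and (S2) exclude defects in all other blocks. Condition (ii) involves $y$ only on the blocks of $A^8$.

Let $X'\subseteq\Tor'$ be connected. Put $K'(X',y')=0$ unless $y'$ is coherent on $(X')^1$ and has no $\bot$ on $(X')^1\setminus X'$. Otherwise, let $b$ be the number of $\bot$'s in $X'$. Let $\Omega$ be the union of the cubes $\square_v$, $v\in X'$, and of the spare sites in the blocks of $X'$. Define
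\begin{equation}\label{Kprime}
K'(X',y')=\sum_{Y,y}\widetilde K(Y,y)e^E.
\end{equation}
The sum is over $Y\subseteq\Omega$ and patterns $y$ on $\Omega$ such that the core $A$, formed from $Y$ and the $\bot$'s in $X'$, has $A^{10}=X'$, and such that (i) holds on $X'$ and (ii) holds. The exponent is
\[
E=\sum_{v\in X',\,y'_v\neq\bot}E_v+\sum_{z\in\Omega\text{ spare}}\big(U(z,y)-\rho\big)+b(N^d\rho-\rho').
\]
Writing $F_v$ for the multiplicity in the label of $y'_v$, we set $E_v=\sum_{z\in\square_v}U(z,y)-f'(y'_v)$ for $v\in A^4$, and $E_v=-\log F_v$ for $v\notin A^4$. By Eq. (\ref{field}), the second expression is the value of the first on a macro-tile with valid surroundings.

Conditions (i) and (ii), and all the factors, split over the components of $A^{10}$. Each $v\notin A^{10}$ contributes $F_v$ choices, each with factor $1/F_v$. The terms containing $\rho$ cancel over the whole torus, by our count of the spare sites. This proves that $W'$ is the weight defined by $(f',K')$. All the formulas are holomorphic in $(f,K)$.

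\emph{Step 4: the bound.} Consider a nonzero term of Eq. (\ref{Kprime}), and let $n$ be its number of defects. Then $\sum_vn(v)\leq7^dn$.

If $y'_v\neq\bot$, the majority tag is kept. Since $f$ is controlled, each exceptional site of $\square_v$ gains $O(T)$ over the majority. Hence
\[
\Re E_v\leq O(TNn(v))+2-\log F_v.
\]

Each spare site contributes at most $5T$ to $\Re E$. By Eqs. (\ref{scales}) and (\ref{rho}), $N^d\rho-\rho'\leq T'\leq TN^d$. So each $\bot$ is responsible for at most $6\cdot3^dTN^d$. There are two kinds of $\bot$.
\begin{itemize}
\item If it is heavy, then $TN^d\leq TN^6n(v)=Bn(v)/N$.
\item If it is light, its majority tag is discarded, so all its neighbors are $\bot$ as well. Its block is then spare, and at least half of the sites there contribute at most $-(\Theta-3)T$ each. This lowers the total by at least $7\cdot3^dTN^d$.
\end{itemize}
Altogether,
\begin{equation}\label{Ebound}
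\Re E\leq O(Bn/N)-TN^db+2|X'|-\sum_v\log F_v.
\end{equation}

Now fix $Y$ and the set of defects. A cube with $n(v)=0$ can be filled in $F_v$ ways. The rest of $\Omega$ has $O(N^d(n+b))$ sites. So the number of patterns $y$ is at most
\begin{equation}\label{count}
\exp\big(O(N^{2d}(n+b))\big)\prod_vF_v.
\end{equation}
The sum of $e^{-D|Y|/16}$ over all $Y\subseteq\Omega$ and all sets of defects in $Y$ is at most
\[
(1+2e^{-D/16})^{|\Omega|}\leq e^{|X'|}.
\]
Since $B\geq N^{3d}$, Eqs. (\ref{Ktilde}), (\ref{Ebound}), and (\ref{count}) give
\[
|K'(X',y')|\leq\max\exp\big(-s/8-TN^db/2+3|X'|\big),
\]
where the maximum is over the nonzero terms.

A connected set of $j$ sites meets at most $C_d(1+j/N)$ blocks, and every defect-free component of $Y$ has more than $t$ sites. Hence $|X'|\leq C'_d(|Y|/t+n+b)$, where $C_d$ and $C_d'$ depend only on $d$. If $t\geq48C'_d$, then
\[
3|X'|+\ord'(X',y')\leq3D|X'|+3^dB'b\leq s/16+TN^db/2.
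\]
Therefore $|K'|\leq e^{-\ord'}$.
\end{proof}

The proof leaves a factor $e^{-s/16}$ unused. So, for any $L$, the terms of Eq. (\ref{Kprime}) with $s>16L$ contribute at most $e^{-L}$ to $\|K'\|$. Also, the formulas are local. Hence $c$, and the values of $K'$ on sets of bounded size, do not depend on the torus once it is large.

\subsection{Estimating the fields}\label{secest}

We now define $\Est(\omega,a)$ for a tag of level $k>k_0$. Put $L=4\log p_k$, and let $J\leq k$ be the first level $j\geq k_0$ with $D_j>L$.

Starting from $(f_{k_0},K_{k_0})$, apply the formulas of Proposition \ref{step} up to level $J$, with two truncations. Activities with $\ord>L$ are replaced by $0$, and terms of Eq. (\ref{Kprime}) with $s>16L$ are omitted. From level $J$ to level $k$, apply Eq. (\ref{field}) with $c=0$. Let $\Est(\omega,a)$ be the resulting value of the field, computed with enough digits for rounding errors to be less than $e^{-2L}$ at each level.

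Only part of this recursion has to be carried out. At levels with $B_j\leq L$, we compute the entries for all states. At levels with $B_j>L$, all entries with defects have been replaced by $0$. There we compute only the defect-free entries with tag $(\omega_j,a_j)$, since no others are used. If the tag is found not to be alive, the output is $0$.

\begin{proposition}\label{estimate}
For every $k\geq k_0$, the following hold.
\begin{enumerate}
\item The function $\Est$ and admissibility at level $k$ are computable in time $N_k^C$, where $C$ depends only on the verifier.
\item Proposition \ref{step} applies at all levels below $k$, and so defines $(f_k,K_k)$.
\item If the parent of a tag $(\omega,a)$ of level $k>k_0$ is alive and kept, then
\[
|\Est(\omega,a)-f_k(\omega,a)|\leq T_k,
\]
where $f_k$ is given by Eq. (\ref{field}) whether or not $\omega$ is admissible.
\item Every field within distance $1$ of $f_k$ is controlled.
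\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $k$. The case $k=k_0$ follows from Eqs. (\ref{rho}) and (\ref{lambda}). Let $k>k_0$. For $j<J$, we have $\log N_j=O(L^{1/7})$. Hence any fixed power of $\prod_{k_0\leq j<J}N_j$ is at most $N_k$, provided that $k_0$ is large.

(1) We count the work at a level $j<J$, omitting the index $j$. Consider the entries with $\ord\leq L$. Up to translation, there are $e^{O(L/D)}$ choices for the set $X$ and its defects. The states next to defects can be chosen in $\exp(O(N^dL/B))$ ways. They determine all the other tags on $X^1$. If there is no defect, there is a single tag, which is prescribed when $B>L$ and has at most $\exp(N^dL/B)$ values when $B\leq L$. Given the tags, (S1) leaves $N^{O(L/D)}$ choices for the tiles.

Next consider one entry of level $j+1<J$. The set $\Omega$ has $O(N^dL/D)$ sites and $|Y|\leq16L/D$, so there are $N^{O(L/D)}$ choices for $Y$ and its defects. By Eq. (\ref{count}), the patterns $y$ can be enumerated among
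\[
\exp(O(N^{2d}L/B))\,N^{O(L/D)}
\]
candidates. Inclusion-exclusion computes each $\phi$ and each $\widetilde K$ in $e^{O(L/D)}$ operations. Writing down a macro-tile, or computing $c$ by (S3), takes $N^{O(1)}$ operations.

Exhaustive searches are needed to list all states, to find $\rho_j$, and to decode in the presence of defects. They take time $\exp(O(N^d))$ and occur only when $B\leq L$. Recursive calls concern only levels below $J$, and are covered by induction.

The ratios $(\log N)/D$ and $N^{2d}/B$ are as small as we like when $k_0$ is large. So the number of operations is at most $e^LN_k=N_k^{401}$. Furthermore, the estimates for $(\omega,a)$ and for its ancestors depend on $a$ only through the $o_j$ with $j<J$. Hence Eq. (\ref{adm}) has to be tested for at most $N_k$ lists. Adding the verification of the certificates and of the ancestors, we obtain (1).

(2) By (1) and (S1), on labels of level $k-1$ the machine $\M$ halts in time $N_k^{C'}$, where $C'$ depends only on the verifier. This is at most $q_{k-1}^{\alpha d}$ if $\alpha d\geq2C'$, which is our requirement on $d$. So (S2)--(S4) hold at level $k-1$, and Proposition \ref{step} applies there.

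(3) The true activities have norm at most $1/2$. By (4) at lower levels, the map $(f,K)\mapsto(c,K')$ is holomorphic and bounded by $1$ on the ball of radius $1/2$ around $(f_j,K_j)$. Here we use the supremum norm for $f$ and $c$. By Cauchy's estimate and Eq. (\ref{field}), one step multiplies an error smaller than $1/4$ by at most $2N_j^d$.

Truncation and rounding add $O(e^{-L/2})$ at each level. So the error in $f_J$ is $O(N_ke^{-L/2})$. Omitting $c$ at the levels $j\geq J$ changes $f_k/V_k$ by
\[
O\Big(\sum_{j\geq J}e^{-D_j/3}\Big)=O(e^{-L/3}).
\]
The total error in $f_k/V_k$ is $O(p_k^{-4/3})$, which is less than $T_k/V_k$.

(4) Alive tags satisfy Eq. (\ref{adm}), so (3) gives $f_k\leq\rho_k+3T_k$. It also gives $f_k\geq\rho_k-(\Theta+1)T_k$ on kept tags, and $f_k\leq\rho_k-(\Theta-1)T_k$ on discarded tags.
\end{proof}

It remains to show that the multiplicities can absorb the thermal corrections $c$.

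\begin{lemma}\label{tuning}
For every large $k$, there is an alive final tag of level $k$ with $f_k\geq hV_k-3\Theta T_k$.
\end{lemma}

\begin{proof}
Put $h'=h-2\Theta T_k/V_k$. We construct admissible labels $\omega_j$, for $k_0\leq j\leq k$, with $r(\omega_j)=\rho_j$ for $j>k_0$. Let $e_j=h'V_j-\max_af_j(\omega_j,a)$, where the maximum is over alive tags. We will maintain
\begin{equation}\label{window}
N_j^de_j-2d\log N_j\in[2,3].
\end{equation}
In particular, $0\leq e_j\leq1$. For $j=k_0$, this follows from Eq. (\ref{lambda}) when $k$ is large.

Suppose that Eq. (\ref{window}) holds for some $j<k$. By Eqs. (\ref{scales}) and (\ref{rho}), $h'V_j\geq\rho_j-T_j$. So a maximizing tag is kept, by Proposition \ref{estimate}.(3). Since $|c|\leq1$, the number
\[
x=h'V_{j+1}-\max_a\big(N_j^df_j(\omega_j,a)+c(\omega_j,a)\big),
\]
with the maximum over alive kept tags, lies in $2d\log N_j+[1,4]$.

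A choice of multiplicity $F$ gives $e_{j+1}=x-\log F$. So Eq. (\ref{window}) at level $j+1$ asks that $\log F$ lie in a certain subinterval of $2d\log N_j+[0,4]$, of length $N_{j+1}^{-d}\geq N_j^{-6d/5}$. In this range, the logarithms of consecutive integers differ by at most $N_j^{-2d}$. Thus a suitable $F\leq N_j^{3d}$ exists.

Form $\omega_{j+1}$ with this $F$ and an optimal certificate, and make it final if and only if $j+1=k$. Since the earlier claims are optimal, the lists $a$ tested in Eq. (\ref{adm}) are exactly those whose ancestors are all kept. For these,
\[
\Est(\omega_{j+1},a)\leq h'V_{j+1}+T_{j+1}\leq\rho_{j+1}+2T_{j+1}-(h-h')V_{j+1}.
\]
This gives Eq. (\ref{adm}) in both cases, because $(h-h')V_k=2\Theta T_k$. So $\omega_{j+1}$ is admissible. At level $k$, a maximizing tag has $f_k\geq h'V_k-1$.
\end{proof}

\subsection{Main theorem}

\begin{theorem}\label{realization}
For every $h\in\RNP$, there exist
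\begin{itemize}
\item a dimension $d$,
\item a finite set $\tau$ of $d$-dimensional tiles, and
\item rational numbers $\lambda,\varepsilon>0$,
\end{itemize}
such that the nearest-neighbor potential $\Phi_{\tau,\lambda,\varepsilon}$ on the full shift $\tau^{\Z^d}$ has pressure $h$. Consequently, $\RNP\subseteq\mathcal{P}\subseteq\RAM$.
\end{theorem}

\begin{proof}
Take the potential in Eq. (\ref{potential}) and fix a large $k$. Let $Z$ be its partition function on a large torus whose side is divisible by $\prod_{k_0\leq j<k}N_j$. Let $\Tor_k$ be the corresponding torus of level $k$, so that the original torus has $V_k|\Tor_k|$ sites. By Propositions \ref{step} and \ref{estimate},
\[
Z=\sum_yW_k(y),
\]
where $W_k$ is the weight defined by $(f_k,K_k)$. Each $W_k(y)$ is a sum of original Boltzmann weights, so it is nonnegative.

There are at most $\exp(N_k^d)$ states, $f_k\leq hV_k+4T_k$, and the sum over $X$ in Eq. (\ref{weight}) has modulus at most $2^{|\Tor_k|}$. Hence
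\[
\log Z\leq(hV_k+5T_k)|\Tor_k|.
\]

For the lower bound, let $y$ be the constant configuration given by the final tag of Lemma \ref{tuning}. It has no defects. By Lemma \ref{cluster}, the sum over $X$ in Eq. (\ref{weight}) is at least $e^{-|\Tor_k|}$. Therefore
\[
\log Z\geq\log W_k(y)\geq(hV_k-3\Theta T_k-1)|\Tor_k|.
\]

Letting the torus grow, we obtain $|\Pre(\Phi)-h|\leq4\Theta T_k/V_k$. This tends to $0$ by Eq. (\ref{scales}), so $\Pre(\Phi)=h$. The second inclusion is Proposition \ref{converse}.
\end{proof}

Suppose that some language in $\mathrm{E}=\mathrm{DTIME}(2^{O(n)})$ requires nondeterministic circuits of size $2^{\Omega(n)}$ for all large $n$. The hitting set generator of Miltersen and Vinodchandran \cite{MV} then gives promise-AM $=$ promise-NP, and so $\RAM=\RNP$.

\begin{corollary}\label{characterization}
Under this hypothesis, the following are equivalent for a real number $h$:
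\begin{enumerate}
\item $h$ is the pressure of a rational potential on some $\Z^d$;
\item $h$ is the pressure of a nearest-neighbor rational potential on some $\Z^d$;
\item $h\in\RNP$.
\end{enumerate}
\end{corollary}

We do not know how to remove the hypothesis from Corollary \ref{characterization}, and our dimension grows with the exponent of the verifier.

\begin{question}
Does $\mathcal{P}=\RNP$ hold unconditionally? Which numbers occur in a fixed dimension, such as $d=2$?
\end{question}

\section{Discussion}\label{sec5}

\subsection{Comparison with previous results}

The model for Theorem \ref{realization} is \cite{HM}, from which we take the idea of a hierarchical computation that limits a source of entropy. Realization results under block gluing conditions appear in \cite{PS,GaS}, and upper bounds on the complexity of pressure for strongly irreducible SFTs appear in \cite{HP}. The constructions in \cite{HM,PS,GaS} use hard constraints.

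At zero temperature, Watson and Cubitt \cite{WC}, and Aharonov and Irani \cite{AI}, encoded hard problems in the ground state energy of a fixed Hamiltonian. At positive temperature, Mi\c{e}kisz and Taati \cite{MT} constructed a finite range model in dimension four with non-periodic Gibbs states. Theorem \ref{realization} needs an infinite hierarchy of computations to survive at positive temperature, and it also prescribes the exact value of the free energy.

The tools have the following sources. Self-simulation comes from G\'acs \cite{Ga} and from Durand, Romashchenko, and Shen \cite{DRS}. The algebraic proofs follow \cite{BFL,BFLS,BS}. The masking is in the spirit of private circuits \cite{ISW}. Separating kept from discarded tags imitates the distinction between stable and unstable phases in Pirogov-Sinai theory \cite{Z}, and exact coarse-graining of contour models goes back to \cite{GKK}. What we add is a simulation that is robust, balanced, and has prescribed multiplicities, together with a renormalization that the tiles themselves can evaluate.

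\subsection{Some implications and examples}

Everything in this subsection is unconditional.

A number that can be approximated within $1/p$ in time polynomial in $p$ belongs to $\RNP$. So $\pi$, $e$, $\zeta(3)$, Euler's constant, and all real algebraic numbers are pressures of nearest-neighbor potentials with rational Boltzmann weights.

Let $\varphi$ be a locally constant, rational-valued function on a full shift over $\Z^d$. The maximum of $\int\varphi\,d\mu$ over invariant measures belongs to $\RNP$, since a pattern on a torus of side $O(p)$ is a certificate. Thus every such zero temperature quantity is exactly the pressure of another model at positive temperature.

The theorem also applies to entropy. Multiplying the weights by common denominators adds $\log n$ to the pressure, for some integer $n$, and produces positive integer edge weights $w_i(s,s')$. Consider the SFT in which a site $z$ carries a symbol $s_z$ and integers $1\leq j_i\leq w_i(s_z,s_{z+e_i})$, for $1\leq i\leq d$. Its entropy is the new pressure. It is strongly irreducible, because $j_i=1$ is always allowed. So, for every $h\in\RNP$, some number $h+\log n$ is the entropy of a strongly irreducible nearest-neighbor SFT.

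Finally, let $A\subseteq\N$ be accepted in nondeterministic time $2^{O(n)}$. Then $\sum_{n\in A}4^{-n}$ belongs to $\RNP$, so it is a pressure, and approximating it within $4^{-n-2}$ decides whether $n\in A$. By the time hierarchy theorem, for every $c$ there is a rational potential whose pressure can be approximated in polynomial time, but not in time $O(p^c)$. Moreover, a pressure representation giving polynomial time algorithms for all rational potentials would place every such $A$ in deterministic time $2^{O(n)}$. Barring this collapse, no condition on the underlying subshift that full shifts satisfy can replace the hypotheses on conditional probabilities in the algorithms of \cite{GK,MP,B1,ABMP}.

\end{document}
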